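\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fl}{\mathscr{F}\ell}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\capa}{\operatorname{cap}}

\title{Unique continuation and the sharp $q$-expansion principle at infinite level}
\author{Claude}
\date{Autonomous unpublished manuscript}

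\begin{document}
\maketitle

\begin{abstract}
We prove an identity theorem for functions on an arbitrary tower of finite covers of connected normal rigid spaces. For Shimura varieties of Hodge type, we determine the Zariski closure of every union of fibres of the Hodge--Tate period map, in terms of potential theory on the flag variety. As an application, we find the exact range of the $q$-expansion principle on modular curves at infinite level: the cusps above a compact set $E\subset\P^1(\Q_p)$ determine a function if and only if $E$ has positive capacity. When the capacity is zero, expansions given near $E$ can always be interpolated.
\end{abstract}

\section{Introduction}

Fix a prime $p$ and let $C$ be the completion of $\overline{\Q}_p$, with $|p|=p^{-1}$. For a neat tame level $K^p\subset\GL_2(\A_f^p)$, Scholze \cite{Sch15} constructed a perfectoid modular curve $\X_{K^p}$ and its Hodge--Tate period map
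\[\pi_\HT:\X_{K^p}\to\fl=\P^1.\]
The sheaf $\O_{K^p}=\pi_{\HT*}\O_{\X_{K^p}}$ computes completed cohomology, and it is the basic object in the work of Pan \cite{PanI,PanII}. Heuer \cite{Heu} showed that each cusp of $\X_{K^p}$ is the centre of a perfectoid open disc, on which $\pi_\HT$ is constant with value in $\P^1(\Q_p)$. A section of $\O_{K^p}$ therefore has an expansion
\[\sum_{n\in\Z[1/p]_{\ge0}}a_nq^n\]
at each cusp above its domain. By \cite[Proposition 6.1]{Heu}, a function on an overconvergent anticanonical locus $\X_{K^p}(\epsilon)_a$ is determined by these expansions.

Qiu \cite{Qiu} computed the Fontaine operator on $q$-expansions and recovered Pan's formula for it. To pass from the cusps to the rest of the curve, Qiu combines Heuer's principle with Pan's power series description of locally analytic functions. Nothing similar is available for a general function at infinite level, which is only a uniform limit of functions of growing level and has no Taylor series. This leaves two questions. Does analytic continuation hold at infinite level at all? If it does, how many cusps are needed to determine a function?

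In this paper we answer both questions. The first answer needs no group action and allows any ramification. Let $(X_i)$ be a cofiltered system of connected, normal, quasi-compact and separated rigid spaces over $C$, with finite surjective transition maps. Let $\O(\tilde X)$ be the ring of functions on $\tilde X=\varprojlim X_i$ which are locally uniform limits of functions of finite level (see Section \ref{zero}).

\begin{thm}\label{A}
An element of $\O(\tilde X)$ which vanishes on a non-empty open subset of $\tilde X$ is zero. In particular, $\O(\tilde X)$ is an integral domain.
\end{thm}

This applies to connected components of quasi-compact open subsets of minimally compactified Shimura varieties of any type, with infinite level at any set of primes. The closest earlier statement we know is Heitmann's theorem \cite{Hei} that the $p$-adic completion of the absolute integral closure of a complete local domain of mixed characteristic is a domain.

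For the second question we consider any Shimura datum $(G,X)$ of Hodge type, and keep the notation $\pi_\HT:\X_{K^p}\to\fl$ and $\O_{K^p}$. Let $U\subset\fl$ be a connected affinoid which is small in the sense of Definition \ref{small}; such sets form a basis. Let $\PP(U)$ be the set of uniform limits of functions $\max_i|h_i|^{s_i}$, with finitely many $h_i\in\O_{\fl}(U)$ and $s_i\in\Q_{>0}$. For a set $E$ of rank one points of $U$, define its \emph{pluripolar hull} by
\[\widehat E=\{y\in U\ :\ u(y)=0\text{ for every }u\in\PP(U)\text{ which vanishes on }E\}.\]
This definition makes no reference to the Shimura variety.

\begin{thm}\label{B}
Let $U$ and $E$ be as above.
\begin{enumerate}
\item The common zero set of the functions in $\O_{K^p}(U)$ which vanish on $\pi_\HT^{-1}(E)$ is $\pi_\HT^{-1}(\widehat E)$. In particular, restriction to $\pi_\HT^{-1}(E)$ is injective if and only if $\widehat E=U$.
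\item If $\widehat E=E$, then every section of $\O_{K^p}$ on an affinoid neighbourhood of $E$ agrees on $\pi_\HT^{-1}(E)$ with a section on $U$.
\item If $E$ contains an orbit of an open subgroup of $G(\Q_p)$, then $\widehat E=U$.
\end{enumerate}
\end{thm}

\begin{cor}\label{Newton}
Let $U\subset\fl$ be any connected open subset. A section of $\O_{K^p}$ on $U$ is determined by its restriction to the preimage of any one Newton stratum which meets $U$.
\end{cor}

For the supersingular stratum of the modular curve, this is close in spirit to Howe's evaluation of modular forms at supersingular points \cite{How}.

On the modular curve the hull can be computed. The capacity of a non-empty compact set $E\subset C$ is
\[\capa(E)=\inf_P\ \sup_{a\in E}|P(a)|^{1/\deg P},\]
where $P$ runs over the non-constant monic polynomials over $C$.

\begin{thm}\label{Cq}
Let $G=\GL_2$, let $U\subset\A^1\subset\P^1$ be a connected affinoid, and let $E\subset U\cap\Q_p$ be non-empty and compact.
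\begin{enumerate}
\item If $\capa(E)>0$, then every $f\in\O_{K^p}(U)$ is determined by its $q$-expansions at the cusps above $E$.
\item If $\capa(E)=0$, then there is a non-zero $f\in\O_{K^p}(U)$ whose $q$-expansions at all cusps above $E$ vanish. Moreover, for every section $f_0$ of $\O_{K^p}$ on a neighbourhood of $E$, some $f\in\O_{K^p}(U)$ has the same $q$-expansions as $f_0$ at all cusps above $E$.
\end{enumerate}
\end{thm}

For example, the cusps above the Cantor set $\{\sum_j\epsilon_jp^{j^2}:\epsilon_j\in\{0,1\}\}$ determine a function, while those above $\{\sum_j\epsilon_jp^{2^j}:\epsilon_j\in\{0,1\}\}$ do not. Proposition \ref{quant} gives part (1) as an inequality with optimal exponent. The dichotomy resembles the theorems of F. and M. Riesz and of Rudin--Carleson on the disc algebra, with capacity in the place of arc length.

The proofs rest on the function $y\mapsto\max_{\pi_\HT(x)=y}|f(x)|$, which we show lies in $\PP(U)$. For this we approximate $\pi_\HT$ by finite morphisms; the idea of approximating its coordinates at finite level comes from \cite{Sch15} and \cite{PanI}. In the other direction, $p$-power roots allow us to turn elements of $\PP(U)$ into functions at infinite level.

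\begin{remark}
Our results concern functions, and we prove no new classicality theorem for Galois representations. In Corollary \ref{font} we deduce the formula for the Fontaine operator directly from Qiu's computation at the cusps. That formula is not new: it is due to Pan \cite{PanII}, the constant is due to Qiu \cite{Qiu}, and Jiang \cite{Jia} has since given another proof.
\end{remark}

\section{Preliminaries}

In this section we collect the potential theory we need. Let $L$ be a complete algebraically closed extension of $\Q_p$. Unless stated otherwise, a point is a point of rank one, and spaces carry the Berkovich topology. For a Banach $L$-algebra $A$ we write $\M(A)$ for its Berkovich spectrum, $\|\cdot\|_E$ for the supremum on $E\subset\M(A)$, and $\|\cdot\|$ for the supremum on $\M(A)$. The supremum over the empty set is $0$.

\begin{defn}
Let $\PP(A)$ be the set of uniform limits on $\M(A)$ of functions $\max_i|h_i|^{s_i}$, with finitely many $h_i\in A$ and $s_i\in\Q_{>0}$. For an affinoid $U$ we put $\PP(U)=\PP(\O(U))$.
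\end{defn}

This is a multiplicative form of the approximable plurisubharmonic functions of \cite{CLD,BE}, with the value $0$ allowed. Elements of $\PP(A)$ are continuous. The class $\PP$ is stable under pullback, finite maxima, products and multiplication by positive constants. If an inequality
\begin{equation}\label{interp}
\|h\|_{E_1}\le\|h\|_{E_2}^{\theta}\,\|h\|_{E_3}^{1-\theta}\qquad(0<\theta\le1)
\end{equation}
holds for all $h\in A$, then it holds for all elements of $\PP(A)$.

The first lemma is standard.

\begin{lem}\label{fibre}
Let $A$ be a normal affinoid domain of dimension $d$, let $B$ be a finite $A$-algebra of pure dimension $d$, and let $g\in B$. There are finitely many $c_i\in A$ and integers $n_i\ge1$ such that
\[\max_{x\mapsto y}|g(x)|=\max_i|c_i(y)|^{1/n_i}\qquad\text{for all }y\in\M(A).\]
\end{lem}
\begin{proof}
Treating the irreducible components separately, we may assume that $B$ is a domain. Then $A\to B$ is injective, for dimension reasons. Since $A$ is normal, the minimal polynomial $P=Y^n+c_1Y^{n-1}+\dots+c_n$ of $g$ lies in $A[Y]$, and $A[g]=A[Y]/(P)$. The map $\M(B)\to\M(A[g])$ is surjective, because $A[g]\to B$ is finite and injective. So the left side is the largest absolute value of a root of $P$ at $y$, which is $\max_i|c_i(y)|^{1/i}$.
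\end{proof}

\begin{lem}\label{mahler}
Let $u\in\PP(L\langle t_1,\dots,t_D\rangle)$ and let $m\ge2$ be an integer. Then
\[\|u\|_{\{|t|\le p^{-m}\}}\le\|u\|_{\Z_p^D}^{1-1/m}\,\|u\|^{1/m}.\]
\end{lem}
\begin{proof}
We may assume that $u=|h|$ with $\|h\|=1$. Let $a>0$ be such that $|h|\le p^{-a}$ on $\Z_p^D$. Put $h_1(t)=h(p^mt)$, and let $Q$ be the sum of the terms of $h_1$ of degree less than $a/m$. Then $\|h_1-Q\|\le p^{-a}$, so $|Q|\le p^{-a}$ on $\Z_p^D$. The Mahler expansion of $Q$ is therefore
\[Q=\sum_{|\alpha|<a/m}b_\alpha\binom t\alpha,\qquad|b_\alpha|\le p^{-a}.\]
Since $\|\binom t\alpha\|\le p^{|\alpha|}$, we get $\|h_1\|\le p^{-a+a/m}$.
\end{proof}

An inequality like (\ref{interp}) cannot carry smallness across the Shilov boundary of an affinoid, as the powers of the coordinate on a closed disc show. Vanishing does propagate, because elements of $\PP$ are continuous.

\begin{prop}\label{uc}
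Let $A$ be an affinoid domain over $L$. If $u\in\PP(A)$ vanishes on a non-empty affinoid subdomain $W$, then $u=0$.
\end{prop}
\begin{proof}
We may assume that $d=\dim A\ge1$. Choose a finite injection $T=L\langle z_1,\dots,z_d\rangle\to A$, and an element of $A$ which generates the extension of fraction fields. Let $P\in T[Y]$ be its minimal polynomial and let $\Delta\neq0$ be the discriminant of $P$. Then
\[A[1/\Delta]=T[1/\Delta][Y]/(P).\]
Some $L$-point of $W$ has $\Delta\ne0$, and after a translation we may assume that it lies above $z=0$. Let $\eta$ be the Gauss point of $\M(T)$. By Lemma \ref{fibre}, the supremum of any $h\in A$ is attained above $\eta$. The same then holds for $u$, so it suffices to show that $u$ vanishes above $\eta$.

We first find a connected curve through all the relevant points. Let $L'$ be the completed algebraic closure of the completed residue field at $\eta$, and let $v\in\O_{L'}^d$ be the tautological point. For a formal power series $h=\sum h_n\in L[[z]]$, with $h_n$ homogeneous of degree $n$, we have
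\[h(tv)=\sum h_n(v)t^n,\qquad|h_n(v)|=\|h_n\|.\]
Hence $h\in T$ if and only if $h(tv)\in L'\langle t\rangle$, and in that case the two norms agree.

We claim that $P(tv,Y)$ is irreducible over the fraction field of $L'\langle t\rangle$. Since $\Delta(0)\ne0$, we can write $P=\prod_i(Y-a_i(z))$ with $a_i\in L[[z]]$. A monic factor of $P(tv,Y)$ has coefficients in $L'\langle t\rangle$, and equals $\prod_{i\in S}(Y-a_i(tv))$ for some subset $S$. By the previous paragraph, $\prod_{i\in S}(Y-a_i(z))$ has coefficients in $T$. As $P$ is irreducible, $S$ is empty or everything.

Let $B$ be the normalization of $L'\langle t\rangle[Y]/(P(tv,Y))$. Then $\M(B)$ is a smooth connected affinoid curve. The natural map $A\to B[1/\Delta]$ lands in $B$, because $A$ is integral over $T$. Over the locus $\Delta\neq0$, the curve $\M(B)$ is the fibre product of $\M(A)$ and the $t$-disc over $\M(T)$. The origin and the Gauss point of the $t$-disc map to $0$ and $\eta$. Thus the image of $\M(B)\to\M(A)$ contains all points above $0$ and $\eta$. In particular, the preimage of $W$ contains a closed disc. Let $\xi$ be its Gauss point, so that $u(\xi)=0$.

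By the semistable reduction theorem for affinoid curves \cite{BL}, there is a finite connected graph $\Sigma\subset\M(B)$ whose vertices include $\xi$ and the Shilov boundary, and whose open edges are skeleta of open annuli. For $h\in B$, the function $\log|h|$ is convex on each edge. Parametrizing an edge linearly by $[0,1]$, we obtain
\[u(\lambda)\le u(0)^{1-\lambda}u(1)^\lambda\qquad(0<\lambda<1).\]
If $u$ vanishes at one end of an edge, it therefore vanishes on the open edge, and by continuity at the other end. So $u$ vanishes on $\Sigma$, hence on $\M(B)$, and hence above $\eta$.
\end{proof}

\section{Zero sets at infinite level}\label{zero}

Let $(X_i)$ be a tower as in Theorem \ref{A}. For an affinoid $V\subset X_i$ with preimages $V_j\subset X_j$, let $\O(\tilde V)$ be the completion of $\varinjlim_j\O(V_j)$ for the supremum norm. An element of $\O(\tilde X)$ is given by a finite affinoid cover of some $X_i$, together with elements of the rings $\O(\tilde V)$ which agree on overlaps. Two such data are identified if they have the same values.

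\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $f$ vanishes on a non-empty open set. After increasing $i$, we may assume that $f$ is given on a cover of $X_i$ by connected affinoids $V$, and that it vanishes above a non-empty affinoid subdomain of one of them. For $y\in X_i$, let $u(y)$ be the maximum of $|f|$ on the fibre of $\tilde X\to X_i$ above $y$. By Lemma \ref{fibre} and uniform convergence, $u|_V\in\PP(V)$ for each $V$.

By Proposition \ref{uc}, $u$ vanishes on one member of the cover. By the same proposition, if it vanishes on one member, then it vanishes on every member which meets it. Since $X_i$ is connected, $u=0$, and so $f=0$.

Finally, if $fg=0$ and $f\ne0$, then $g$ vanishes on the non-empty open set where $f\neq0$. Hence $g=0$.
\end{proof}

Next we construct functions with prescribed zeros. The following statement fails for affinoid algebras, and its proof uses $p$-power roots in an essential way.

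\begin{prop}\label{ext}
Let $R$ be a perfectoid $C$-algebra, let $u\in\PP(R)$, and let $Z=\{u=0\}\subset\M(R)$. Let $S$ be the completion of $R$ for the seminorm $\|\cdot\|_Z$.
\begin{enumerate}
\item Every $s\in S$ with $\|s\|_Z<c$ is the image of some $e\in R$ with $\|e\|\le c$.
\item For every point $x\notin Z$, there is $f\in R$ with $f|_Z=0$ and $f(x)\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $u\le1/2$. By the approximation lemma \cite[Corollary 6.7]{Sch12}, for $h\in R$ and $\epsilon>0$ there is $g\in R^\flat$ with $\max(|h|,\epsilon)=\max(|g^\sharp|,\epsilon)$. In the definition of $\PP(R)$ we may take the exponents in $\Z[1/p]$. So for each $0<\delta\le1/2$, there are $g_1,\dots,g_r\in R^\circ$ in the image of $\sharp$ such that
\begin{equation}\label{approx}
\bigl|\,u-\max_i|g_i|\,\bigr|\le\delta.
\end{equation}
They come with compatible $p$-power roots.

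We first prove an approximate version of (1): \emph{if $f\in R$, $\|f\|_Z<c$ and $\nu>0$, then there is $e\in R$ with $\|e\|\le c$ and $\|f-e\|_Z\le\nu$.}

Choose $\lambda\in C$ with $\|f\|_Z<|\lambda|<c$. By compactness there is $\varpi\in C$, with $0<\rho=|\varpi|\le1/2$, such that $|f|<|\lambda|$ on $\{u\le2\rho\}$. Fix compatible $p$-power roots of $\varpi$. Choose first $\epsilon>0$ and then $0<\delta\le\rho$ such that
\[|\lambda|\rho^{-\epsilon}\le c,\qquad|\lambda|(\delta/\rho)^\epsilon\le\nu.\]
Take $g_i$ as in (\ref{approx}), and let $W$ be the rational subset where $|g_i|\le\rho$ for all $i$. Then $Z\subset W\subset\{u\le2\rho\}$, so $\|f/\lambda\|_W<1$. By \cite[Lemma 6.4]{Sch12}, the ring $\O(W)^\circ$ is almost equal to the $p$-adic completion of $R^\circ[(g_1/\varpi)^{1/p^\infty},\dots,(g_r/\varpi)^{1/p^\infty}]$. Hence there is a finite sum
\[F=\lambda\sum_{\alpha\in\Z[1/p]_{\ge0}^r}a_\alpha\,(g/\varpi)^\alpha,\qquad a_\alpha\in R^\circ,\]
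with $\|f-F\|_W\le\nu$. Let $e$ be the sum of the terms of total degree $\sum_i\alpha_i\le\epsilon$. Then $\|e\|\le|\lambda|\rho^{-\epsilon}\le c$. On $Z$, each remaining term is at most $|\lambda|(\delta/\rho)^\epsilon\le\nu$. This proves the approximate version.

Now let $s$ be as in (1). Since $R$ has dense image in $S$, we can choose $e_0,e_1,\ldots\in R$ inductively such that $\|e_n\|\le2^{-n}c$ and $\|s-e_0-\dots-e_n\|_Z<2^{-n-1}c$. Then $e=\sum e_n$ proves (1).

For (2), take $\delta<u(x)/2$ in (\ref{approx}). Some $g_i$ then satisfies $|g_i(x)|>\delta\ge\|g_i\|_Z$. By (1) there is $e\in R$ which agrees with $g_i$ on $Z$ and has $\|e\|<|g_i(x)|$. Take $f=g_i-e$.
\end{proof}

Now let $(G,X)$ be a Shimura datum of Hodge type, of dimension $d$, and let $K^p$ be a sufficiently small tame level. For a compact open subgroup $K\subset G(\Q_p)$, let $\X_{K^pK}$ be the compactified Shimura variety over $C$ used in \cite[\S IV.1]{Sch15}. It is reduced, proper and of pure dimension $d$, and the transition maps are finite and surjective. For Siegel varieties, and in particular for modular curves, it is the minimal compactification.

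By \cite[Theorem IV.1.1]{Sch15} and \cite[Theorem 2.1.3]{CS}, there is a perfectoid space $\X_{K^p}\sim\varprojlim_K\X_{K^pK}$, with a $G(\Q_p)$-equivariant map $\pi=\pi_\HT$ to a $d$-dimensional flag variety $\fl$ of $G$. We let $G$ act on the right.

\begin{defn}\label{small}
An affinoid $U\subset\fl$ is small if the following conditions hold.
\begin{enumerate}
\item $U$ is a rational subset of a closed polydisc in an open Bruhat cell $\A^d_C\subset\fl$.
\item $\pi^{-1}(U)=\Spa(R,R^+)$ is affinoid perfectoid. For all small $K$ it is the preimage of an affinoid $\Spa(R_K,R_K^\circ)\subset\X_{K^pK}$, and $\bigcup_KR_K$ is dense in $R$.
\end{enumerate}
\end{defn}

The theorem of Scholze just cited gives an affinoid cover of $\fl$ whose members satisfy (2), and (2) passes to rational subsets. So connected small affinoids form a basis of the adic topology.

Fix a connected small $U$. Put $A=\O_{\fl}(U)$ and $R=\O_{K^p}(U)$, and let $z=(z_1,\dots,z_d)$ be the coordinates of the cell. Since $U$ is rational, there is $r_0\in p^\Q$ such that $U$ is stable under translation by the polydisc of radius $r_0$.

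\begin{lem}\label{finite}
If $z'\in R_K^d$ satisfies $\|z'-\pi^*z\|<r_0$, then $z'$ defines a finite morphism $\phi:\Spa(R_K,R_K^\circ)\to U$.
\end{lem}
\begin{proof}
The map lands in $U$ by the choice of $r_0$. For $a\in A^\circ$, Taylor expansion gives $|a(y+t)-a(y)|\le|t|/r_0$. So $\phi$ and $\pi$ induce the same map $A^\circ/A^{\circ\circ}\to R^\circ/R^{\circ\circ}$.

Let $R'$ be the integral closure of $\pi^*A^\circ+R^{\circ\circ}$ in $R$. We claim that $R_K^\circ\subset R'$. By \cite[Lemma 3.3]{Hub}, it suffices to show that every map $(R,R')\to(L,L^+)$, with $L$ complete and algebraically closed and $L^+$ an open bounded valuation subring, sends $R_K^\circ$ into $L^+$.

Such a map gives a point $\Spa(L,\O_L)\to\X_{K^p}$. It extends to $\Spa(L,L^+)$, because all the spaces of finite level are proper. Since $\fl$ is separated, the composite of this extension with $\pi$ is the map to $U$ defined by $(A,A^\circ)\to(L,L^+)$. So the extension lands in $\pi^{-1}(U)$, and its image at level $K$ lies in $\Spa(R_K,R_K^\circ)$. This proves the claim.

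The inclusion $R_K\subset R$ is isometric, so it is injective on reductions. Hence the map
\[A^\circ/A^{\circ\circ}\to R_K^\circ/R_K^{\circ\circ}\]
induced by $\phi$ is integral. A map of affinoid algebras with integral reduction is finite \cite[Theorem 6.3.5/1]{BGR}.
\end{proof}

For $f\in R$ and $y\in U$, put
\[\|f\|_y=\max_{\pi(x)=y}|f(x)|.\]
We use the same notation for a point $y\in U(L)$, where $L/C$ is a complete algebraically closed extension.

We also need coordinates on the group. Given $K$, choose a basis $X_1,\dots,X_D$ of the Lie algebra of $G(\Q_p)$, and put $g(t)=\exp(\sum t_iX_i)$. After multiplying the basis by a power of $p$, we may assume that $g(\Z_p^D)\subset K$ and that $(y,t)\mapsto yg(t)$ is a morphism $U\times\{|t|\le1\}\to U$.

Since $G$ acts transitively on $\fl$, the derivative of this morphism in $t$ at $t=0$ is a surjection $A^D\to A^d$. Let $M$ be a right inverse. Then
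\[z(yg(Ms))=z(y)+s+O(|s|^2),\]
uniformly in $y$. The inverse function theorem now gives the following.
\begin{itemize}
\item[$(*)$] For each $m$ there is $r_m\in p^\Q$, with $r_m<r_0$, such that for all $L$ and all $y,y'\in U(L)$ with $|z(y')-z(y)|\le r_m$, we have $y'=yg(t)$ for some $t$ with $|t|\le p^{-m}$.
\end{itemize}

\begin{prop}\label{psh}
For every $f\in R$, the function $y\mapsto\|f\|_y$ lies in $\PP(U)$.
\end{prop}
\begin{proof}
By density and scaling, we may assume that $f\in R_K$ and $\|f\|\le1$. For $y\in U(L)$ and $r\in p^\Q$ with $r<r_0$, let $u_r(y)$ be the maximum of $|f|$ on the compact set
\[\{x\in\M(R\widehat\otimes_CL)\ :\ |z(\pi(x))-z(y)|\le r\}.\]
Equivalently, $u_r(y)$ is the supremum of $\|f\|_{y'}$ over the points $y'$, with values in extensions of $L$, such that $|z(y')-z(y)|\le r$. By compactness, $u_r(y)$ decreases to $\|f\|_y$ as $r\to0$.

We first show that $u_r\in\PP(U)$. Choose $K'\subset K$ and $z'\in R_{K'}^d$ with $\|z'-\pi^*z\|\le r$, and let $\phi$ be the finite morphism of Lemma \ref{finite}. By the ultrametric inequality, $u_r$ is unchanged if we replace $\pi$ by $\phi$ in its definition. Let $c_i$ and $n_i$ be given by Lemma \ref{fibre} for $\phi$ and $f$. Taking the supremum of $|c_i|$ over the polydisc of radius $r$ around $y$, we get
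\[u_r(y)=\max_{i,\alpha}\Bigl(\Bigl|\frac{\partial^\alpha c_i}{\alpha!}(y)\Bigr|\,r^{|\alpha|}\Bigr)^{1/n_i}.\]
The terms tend to zero uniformly as $|\alpha|\to\infty$. So $u_r$ is a function on $U$, and it lies in $\PP(U)$.

It remains to show that $u_r$ converges uniformly. Here we use the group action. Fix $y\in U(L)$ and $m\ge2$. Lemma \ref{mahler}, applied to $t\mapsto u_r(yg(t))$, gives
\[\|f\|_{yg(t)}\le u_r(yg(t))\le\Bigl(\max_{t'\in\Z_p^D}u_r(yg(t'))\Bigr)^{1-1/m}\qquad\text{for }|t|\le p^{-m}.\]
Since $f$ is $K$-invariant and $\pi$ is equivariant, the continuous functions $t'\mapsto u_r(yg(t'))$ on $\Z_p^D$ decrease to the constant $\|f\|_y$ as $r\to0$. By Dini's theorem they do so uniformly. Therefore $\|f\|_{yg(t)}\le\|f\|_y^{1-1/m}$ for $|t|\le p^{-m}$, and $(*)$ yields
\[\|f\|_y\le u_{r_m}(y)\le\|f\|_y^{1-1/m}.\]
As $m\to\infty$, the function $a^{1-1/m}$ tends to $a$ uniformly on $[0,1]$. This completes the proof.
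\end{proof}

Taking $f=1$ shows that the image of $\pi$ either contains $U$ or is disjoint from it. Since $\fl$ is connected, $\pi$ is surjective on points.

\begin{proof}[Proof of Theorem \ref{B}]
(1) Suppose that $f\in R$ vanishes on $\pi^{-1}(E)$. The function $y\mapsto\|f\|_y$ lies in $\PP(U)$ and vanishes on $E$, so it vanishes on $\widehat E$. Thus $f$ vanishes on $\pi^{-1}(\widehat E)$.

Conversely, suppose that $\pi(x)\notin\widehat E$. Choose $u\in\PP(U)$ which vanishes on $E$ but not at $\pi(x)$. Proposition \ref{ext}(2), applied to $u\circ\pi$, gives a function which vanishes on $\pi^{-1}(E)$ but not at $x$. The statement on injectivity follows, because $\pi$ is surjective.

(2) The space $U$ is compact and metrizable, since $C$ is separable. So $E=\widehat E$ is the common zero set of countably many $u_n\in\PP(U)$, which we may take bounded by $1$. It is then the zero set of $u=\max_np^{-n}u_n\in\PP(U)$.

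Let $V$ be the given neighbourhood and $f_0$ the given section. Choose $\rho\in p^\Q$ with $\{u\le2\rho\}\subset V$, and approximate $u$ within $\rho$ by a function $\max_i|h_i|^{s_i}$. The Weierstrass domain $V'=\{\max_i|h_i|^{s_i}\le\rho\}$ satisfies $E\subset V'\subset V$. Its preimage is a Weierstrass domain in $\pi^{-1}(U)$, so $R$ has dense image in $\O_{K^p}(V')$. Hence $f_0$ is a uniform limit on $\pi^{-1}(E)$ of elements of $R$. Now apply Proposition \ref{ext}(1) to $u\circ\pi$.

(3) Suppose that $E$ contains the $K$-orbit of the point underlying $y\in U(L)$, and that $u\in\PP(U)$ vanishes on $E$. Then $u(yg(t))=0$ for $t\in\Z_p^D$. By Lemma \ref{mahler} the same holds for $|t|\le p^{-2}$. By $(*)$, the pullback of $u$ to $U_L$ vanishes on a polydisc around $y$. Since $U_L$ is smooth and connected, Proposition \ref{uc} gives $u=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Newton}]
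The Newton strata of \cite[\S3.5]{CS} are stable under $G(\Q_p)$ and under generization. Suppose that $f\in\O_{K^p}(U)$ vanishes above a stratum which meets $U$. Choose a connected small affinoid $U'\subset U$ which contains a point of the stratum. It is stable under an open subgroup of $G(\Q_p)$, so $f|_{U'}=0$ by parts (1) and (3) of Theorem \ref{B}.

If another connected small affinoid $U''\subset U$ meets $U'$, then $U'\cap U''$ contains an orbit of an open subgroup. So $f|_{U''}=0$ for the same reason. Since $U$ is connected, $f=0$.
\end{proof}

\section{Applications to $q$-expansions}

From now on $G=\GL_2$. By \cite[Theorem 1.1]{Heu}, in the conventions of \cite[Theorem 3.1]{Qiu}, a cusp of level $K^p\GL_2(\Z_p)$ and a matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_2(\Z_p)$ determine a map from the perfectoid open disc $\{|q|<1\}$ to $\X_{K^p}$. Its image lies in the fibre of $\pi$ above $(c:d)$. Pulling functions back along these maps gives the $q$-expansions at the cusps above $(c:d)$.

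We use the coordinate $z=d/c$ on $\A^1$. The disc $\{|z|\le1\}$ is small by \cite[Theorem III.3.18]{Sch15}, and so are its translates $\{|z|\le p^n\}$. A connected affinoid $U\subset\A^1$ is a rational subset of one of these discs, so it is small.

\begin{lem}\label{qnorm}
Let $f\in\O_{K^p}(U)$ and $y\in U\cap\Q_p$. Then $\|f\|_y$ is the supremum of the absolute values of the coefficients of the $q$-expansions of $f$ at the cusps above $y$.
\end{lem}
\begin{proof}
The supremum of the coefficients at a cusp is the supremum of $|f|$ on the corresponding disc. So both quantities are seminorms bounded by $\|f\|$. By density we may assume that $f$ has level $\Gamma(p^n)$, with $n\ge1$.

The points of $\pi^{-1}(y)$ are the points of the ordinary locus whose canonical line in the Tate module is $y$; see \cite[\S III.3]{Sch15}. Their image at level $\Gamma(p^n)$ is the part $Y$ of the ordinary locus where the canonical subgroup is $y$ modulo $p^n$. By \cite[Theorem 13.7.6]{KM}, $Y$ has a smooth affine formal model whose special fibre is a disjoint union of Igusa curves with their supersingular points removed.

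Each of these curves contains a cusp, whose residue disc is the image of the disc at a cusp above $y$. Scale $f$ so that $\|f\|_Y=1$. The reduction of $f$ is then non-zero on one of the curves, so its Taylor series at a cusp of that curve is non-zero. Hence some coefficient has absolute value $1$.
\end{proof}

For a non-empty compact set $E\subset C$, the infimum defining $\capa(E)$ may be taken over polynomials whose roots lie in $E$. Indeed, replacing a root by a nearest point of $E$ does not increase $|P|$ on $E$. By multiplying such polynomials of equal degree, one sees that a finite union of sets of capacity zero has capacity zero. Write $D(a,r)$ for the closed disc of centre $a$ and radius $r\in p^\Q$.

\begin{lem}\label{cap}
Let $U\subset\A^1$ be a connected affinoid, and let $E\subset U(C)$ be non-empty and compact.
\begin{enumerate}
\item Suppose that $\capa(E)>0$ and $E\subset D(a,r)\subset D(a,r')\subset U$ with $r<r'$. Then every $u\in\PP(U)$ satisfies
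\[\|u\|_{D(a,r)}\le\|u\|_E^\theta\,\|u\|_{D(a,r')}^{1-\theta},\qquad\theta=\frac{\log(r'/r)}{\log(r'/\capa(E))}.\]
\item If $\capa(E)>0$, then $\widehat E=U$. If $\capa(E)=0$, then $\widehat E=E$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume that $u=|h|$ with $\|h\|_{D(a,r')}=1$. Put $b=\|h\|_{D(a,r)}$. Let $P$ be the monic polynomial whose roots are the zeros of $h$ in $D(a,r)$, and let $n=\deg P$. Then $b\le(r/r')^n$, and $|h|=br^{-n}|P|$ on $D(a,r)$. Hence
\[\|h\|_E\ge b\,\Bigl(\frac{\capa(E)}r\Bigr)^n=b\,\Bigl(\frac r{r'}\Bigr)^{n(1/\theta-1)}\ge b^{1/\theta}.\]

(2) Suppose that $\capa(E)>0$. Cover $E$ by finitely many discs $D(a,r)$ with $D(a,pr)\subset U$. One of them meets $E$ in a set of positive capacity. By (1), an element of $\PP(U)$ which vanishes on $E$ vanishes on this disc. It is then zero by Proposition \ref{uc}.

Suppose that $\capa(E)=0$. We follow the classical construction of an Evans potential. After rescaling the coordinate, we may assume that $U\subset D(0,1)$. For $n\ge1$, choose a monic polynomial $P_n$ with roots in $E$ such that $\|P_n\|_E^{1/\deg P_n}\le p^{-2^n}$. The functions
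\[v_N=\prod_{n=1}^N|P_n|^{2^{-n}/\deg P_n}\in\PP(U)\]
decrease to an upper semicontinuous function $u\ge0$. On $E$ we have $v_N\le p^{-N}$. So $u$ vanishes on $E$, and it is continuous at the points of $E$.

The function $\delta(y)=\min_{a\in E}|(z-a)(y)|$ is continuous, and it is positive outside $E$. We have
\[u\ge\delta,\qquad\delta^{2^{-N}}v_N\le u\le v_N.\]
So $u$ is positive and continuous outside $E$. By Dini's theorem, $v_N\to u$ uniformly on $U$. Thus $u\in\PP(U)$, and its zero set is $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cq}]
By Lemma \ref{qnorm}, a function vanishes on $\pi^{-1}(E)$ if and only if its $q$-expansions at the cusps above $E$ vanish. If $\capa(E)>0$, then $\widehat E=U$, and Theorem \ref{B}(1) gives the first assertion.

If $\capa(E)=0$, then $\widehat E=E\ne U$, and Theorem \ref{B}(1) gives a non-zero function which vanishes on $\pi^{-1}(E)$. Any neighbourhood of $E$ contains a finite union of closed discs in $U$ which covers $E$. So Theorem \ref{B}(2) gives the interpolation statement.
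\end{proof}

The same argument controls congruences. Write $\|f\|_E^{q}$ for the supremum of the absolute values of the coefficients of $f$ at the cusps above $E$.

\begin{prop}\label{quant}
Let $E\subset D(a,r)\cap\Q_p$ be compact and of positive capacity, let $r'>r$, and let $\theta$ be as in Lemma \ref{cap}. For every tame level and every $f\in\O_{K^p}(D(a,r'))$,
\[\|f\|_{\pi^{-1}(D(a,r))}\le\bigl(\|f\|_E^{q}\bigr)^\theta\,\|f\|_{\pi^{-1}(D(a,r'))}^{1-\theta}.\]
The exponent $\theta$ cannot be increased.
\end{prop}
\begin{proof}
The inequality follows from Proposition \ref{psh} and Lemmas \ref{qnorm} and \ref{cap}. For the last assertion take $f=P(z)$, where $P$ is monic of degree $n$ with roots in $E$. The three norms are $r^n$, $\|P\|_E$ and $r'^{\,n}$. The number $\|P\|_E^{1/n}$ can be made arbitrarily close to $\capa(E)$, and $r=\capa(E)^\theta\,r'^{\,1-\theta}$.
\end{proof}

\begin{remark}
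Let $0\le n_1<n_2<\cdots$ be integers, and let $E=\{\sum_j\epsilon_jp^{n_j}:\epsilon_j\in\{0,1\}\}$. Then $\capa(E)=p^{-\sigma}$, where $\sigma=\sum_jn_j2^{-j}$. For the upper bound, use the polynomial whose roots are the $2^J$ sums over $j\le J$. For the lower bound, note that for each $a\in E$ the average of $v_p(z-a)$ over $E$ is $\sigma$. This gives the two examples in the introduction.
\end{remark}

Finally we return to the Fontaine operator. For $k\ge1$, let
\[N_k,\ I_{k-1}:\O_{K^p}^{\la,(1-k,0)}\to\O_{K^p}^{\la,(1,-k)}(k)\]
be the Fontaine operator and the intertwining operator of \cite{PanII}, normalized as in \cite{Qiu}. Their known relation now follows from the computation at the cusps, with no use of power series expansions in the interior.

\begin{cor}[Pan, Qiu]\label{font}
If $U\subset\P^1$ is a connected open subset which meets $\P^1(\Q_p)$, then
\[N_k=\frac1{k!\,(k-1)!}\,I_{k-1}\qquad\text{on }\O_{K^p}^{\la,(1-k,0)}(U).\]
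\end{cor}
\begin{proof}
The two operators are compatible with restriction to the cusps \cite[\S4]{Qiu}, and the identity holds on $q$-expansions \cite[Theorem 3.8]{Qiu}. By Lemma \ref{qnorm}, the difference of the two sides, applied to any section, vanishes above $U\cap\Q_p$. By continuity (Proposition \ref{psh}), it vanishes above $U\cap\P^1(\Q_p)$. Now apply Corollary \ref{Newton} to the ordinary stratum $\P^1(\Q_p)$.
\end{proof}

\end{document}
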